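\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Select}{\textnormal{\textsc{Select}}}
\newcommand{\Trial}{\textnormal{\textsc{Trial}}}
\newcommand{\Nd}{N_{\mathrm{data}}}
\newcommand{\Ns}{N_{\mathrm{succ}}}
\newcommand{\Nb}{N_{\mathrm{bad}}}

\title{From Kings to Densities in Hypothesis Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

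\begin{document}
\maketitle

\begin{abstract}
In hypothesis selection we are given $n$ candidate distributions and samples from an unknown distribution $P$. We must output, with probability $1-\delta$, a distribution within total variation distance $C\cdot\OPT+\eps$ of $P$, where $\OPT$ is the distance of the best candidate. The best possible factor is $C=3$ if the output must be a candidate, and $C=2$ otherwise. We study the time and the number of samples needed to attain these factors.

We attain factor $3$ with $s=O(\log(n/\delta)/\eps^2)$ samples in time $O(ns)$, when the candidates can be sampled and their densities evaluated. We show that this time is optimal when $\delta$ is polynomially small in $n$. Earlier near-linear time algorithms with factor $3$ depend polynomially on $1/\delta$.

We attain factor $2$ with the same, optimal, number of samples in time $O(s(n+\eps^{-3}\log(1/\eps)))$. This holds over any domain, and the densities are only compared, never evaluated. The earlier algorithm with a near-optimal number of samples takes time polynomial in the size of the domain. Both of our algorithms resemble the pivot method for finding a king in a tournament.
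\end{abstract}

\section{Introduction}

A hypothesis is a known probability distribution that is offered as an explanation for data. Given hypotheses $H_1,\dots,H_n$ and independent samples from an unknown distribution $P$, we would like an explanation that is almost as good as the best one on the list. We do not assume that $P$ itself is on the list. This is a basic step in density estimation, where the list is often a cover of a larger class and $n$ is very large. Write $d$ for total variation distance, and let $\OPT=\min_j d(P,H_j)$.

\begin{definition}[Hypothesis Selection]
An algorithm \emph{attains factor $C$} if, given $\eps,\delta\in(0,1/2]$, with probability at least $1-\delta$ it outputs a distribution $Q$ with $d(P,Q)\le C\cdot\OPT+\eps$. It is \emph{proper} if $Q$ is always one of the hypotheses, and \emph{improper} otherwise.
\end{definition}

The best factors are known. If the number of samples may not depend on the domain, they are $3$ for proper algorithms and $2$ for improper ones~\cite{Yat85,BKM19}. It is also standard that any constant factor requires $\Omega(s)$ samples for small $\eps$ and $\delta$, where
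\[
s=\frac{\log(n/\delta)}{\eps^2}.
\]
Much less is known about the cost of attaining the best factors. For factor $3$, the fastest algorithms we know of take time $O(n^2s)$~\cite{MS08} or $\tilde O(n/(\delta\eps^2))$~\cite{AACS25}. Both bounds are quadratic in $n$ when $\delta=1/n$. For factor $2$, the best algorithm we know of uses $\tilde O(s)$ samples and takes time polynomial in the size of the domain~\cite{BBEKM21}, so it gives no finite running time for distributions on the real line.

\paragraph*{Models:} The hypotheses have densities, written $H_j(x)$, with respect to a common measure. An algorithm can draw a sample from $P$ or from any $H_j$ in unit time. In the \emph{evaluation model} it can also obtain the value $H_j(x)$ at a sampled point $x$ in unit time. In the weaker \emph{comparison model} it can only ask whether $H_i(x)>H_j(x)$. Points are opaque, in that the algorithm can only store them and pass them to these oracles. Arithmetic on reals, exponentiation, and drawing a uniform number in $[0,1]$ take unit time. The sample complexity counts only the samples from $P$.

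\begin{center}
\textit{Can the optimal factors be attained with $O(s)$ samples, in time linear in $n$,\\ and with high probability?}
\end{center}

We show that the answer is yes, for both factors and in both models.

\subsection{Our Results}

We begin with proper selection. It can be done in the time that it takes to evaluate every hypothesis on every sample once.

\begin{theorem}\label{thm:proper}
In the evaluation model there is a proper algorithm that attains factor $3$ with $O(s)$ samples in time $O(ns)$.
\end{theorem}

This running time is optimal whenever $\delta\le\min\{1/8,n^{-\Omega(1)}\}$, even if we settle for a worse factor:

\begin{theorem}\label{thm:lower}
Let $n\ge2$ and $\eps\le1/8$. Every proper algorithm that attains a finite factor in the evaluation model makes at least $n\ln(1/(4\delta))/(64\eps^2)$ evaluations in the worst case.
\end{theorem}

Our main result concerns improper selection. It removes the extra logarithmic factors from the sample complexity, and it replaces the dependence on the domain by a linear dependence on $n$.

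\begin{theorem}\label{thm:improper}
In the comparison model there is an algorithm that uses $O(s)$ samples and time $O(s(n+\eps^{-3}\log(1/\eps)))$, and outputs a distribution $\hat Q$ such that with probability at least $1-\delta$,
\[
d(\hat Q,H_j)\le d(P,H_j)+\eps\qquad\text{for all }j\in[n].
\]
In particular, it attains factor $2$. The distribution $\hat Q$ is given by a sampler that runs in time $O(\eps^{-3}\log^2(1/\eps))$.
\end{theorem}

Finally, comparisons also suffice for proper selection, at the price of a larger power of $1/\eps$.

\begin{theorem}\label{thm:propercomp}
In the comparison model there is a proper algorithm that attains factor $3$ with $O(s)$ samples in time $O(s(n+1/\eps)\eps^{-2}\log(1/\eps))$.
\end{theorem}

In the comparison model we use random pivots, as does the algorithm of Abboud, Grossman, Naor and Solomon~\cite{AGNS24} that finds a king in a tournament with $O(n)$ expected queries. It compares everyone with a single random \emph{pivot}. Its analysis rests on the fact that the expected share of the players who beat the pivot is the same in every tournament.

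In both models we use a similar fact separately at every point $x$ of the domain, in the tournament where $i$ beats $j$ if $H_i(x)>H_j(x)$. Our estimate of the density at $x$ is the density of the pivot at $x$. A hypothesis gains a point when it beats the pivot on a sample from $P$, and loses a point when it beats the pivot on a sample from our estimate. Its expected gain bounds how much farther it is from our estimate than from $P$. Since the share that beats the pivot is the same in both tournaments, the weighted average of the gains is zero, whatever $P$ is. Exponential weights then keep the total gain of \emph{every} hypothesis small.

\subsection{Related Work}

Yatracos~\cite{Yat85} introduced the minimum distance estimate, which attains factor $3$. See Devroye and Lugosi~\cite{DL01} for this estimate and for the Scheff\'e tournament, which attains factor $9$. Mahalanabis and \v{S}tefankovi\v{c}~\cite{MS08} attained factor $3$ with $O(n^2)$ pairwise tests, or with $O(n)$ tests after preprocessing all pairs of hypotheses. Near-linear time algorithms with larger factors were given by Daskalakis and Kamath~\cite{DK14} and by Acharya et al.~\cite{AFJOS18}. The latter already use random pivots, in the Scheff\'e tournament, and obtain factor $9$.

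Aliakbarpour, Bun and Smith~\cite{ABS24} attained factor $3$ in time $\tilde O(n/(\delta^3\eps^3))$. Aamand, Aliakbarpour, Chen and Silwal~\cite{AACS25} improved this to $\tilde O(n/(\delta\eps^2))$, and theirs are the most recent bounds that we know of. These algorithms only test sets of the form $\{H_i>H_j\}$, so they also apply when the probabilities of these sets are supplied in place of samples from the hypotheses. Our algorithms do need such samples.

Bousquet, Kane and Moran~\cite{BKM19} determined the optimal factors. The goal of being as close to every hypothesis as $P$ is, and the use of dual tests indexed by weights on the hypotheses, come from their paper. Bousquet, Braverman, Efremenko, Kol and Moran~\cite{BBEKM21} reduced the sample complexity of factor $2$ to $\tilde O(s)$, using an entropy-based choice of the weights. Aamand et al.~\cite{AACS25} considered mixtures of the hypotheses as a route to an efficient improper algorithm, and showed that the best factor for mixtures is $3-2/n$. Our output avoids this bound because its mixing weights vary from point to point.

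Our analysis uses the Hedge algorithm of Freund and Schapire~\cite{FS97}. Choosing a prediction that makes the weighted gain vanish for every outcome is the idea behind Blackwell's approachability theorem~\cite{Bla56} and defensive forecasting~\cite{VTS05}. Theorem~\ref{thm:lower} is a routine adaptation of the lower bound for finding a best arm~\cite{MT04}, and we include it to show that Theorem~\ref{thm:proper} is tight.

\subsection{Open Problems}

For constant $\delta$, Theorems~\ref{thm:proper} and~\ref{thm:lower} differ by a factor of $\log n$.

\begin{question}
Can factor $3$ be attained in time $O(n\log(1/\delta)/\eps^2)$?
\end{question}

The running time in Theorem~\ref{thm:improper} is $O(ns)$ only when $n=\Omega(\eps^{-3}\log(1/\eps))$.

\begin{question}
Can the running times in Theorems~\ref{thm:improper} and~\ref{thm:propercomp} be reduced to $O(ns)$ for all $n$ and $\eps$?
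\end{question}

\section{Preliminaries}

The densities $H_1,\dots,H_n$ are fixed nonnegative measurable functions. All integrals are with respect to their common base measure. The distribution $P$ is arbitrary and need not have a density. We assume that $n\ge2$.

\begin{notation}
We write $Pf$ for the expectation of a function $f$ under $P$, and $z_+$ for $\max\{z,0\}$. We fix an index $j^*$ with $d(P,H_{j^*})=\OPT$. A \emph{weight vector} is a probability vector $h$ on $[n]$ with positive entries.
\end{notation}

\begin{definition}
The \emph{total variation distance} is $d(P,Q)=\sup_f(Qf-Pf)$, where $f$ ranges over measurable functions with values in $[0,1]$.
\end{definition}

Thus $Qf-Pf\le2d(P,Q)$ if $f$ has values in $[-1,1]$. If $H$ and $Q$ are probability densities, then $d(H,Q)=\int(H-Q)_+=\frac12\int|H-Q|$.

We use two standard subroutines. An order statistic or a weighted median can be found in linear time~\cite{BFPRT73}. For a weight vector $h$, one can build in time $O(n)$ a table that allows sampling from $h$ in constant time~\cite{Vos91}.

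\subsection{Preliminary Results}

The following two lemmas are known. We state them in the form that we need.

\begin{lemma}[Hedge~\cite{FS97}]\label{lem:hedge}
Let $g^1,\dots,g^N\in[-G,G]^n$, of which at most $N'$ are nonzero, and let $0<\eta\le1/G$. Let $h^t$ be the weight vector with $h^t_j$ proportional to $\exp(\eta\sum_{r<t}g^r_j)$. Then for every $j$,
\[
\sum_t g^t_j\le\sum_t\ip{h^t}{g^t}+\frac{\ln n}{\eta}+\eta G^2N'.
\]
\end{lemma}

\begin{proof}
Let $W_t=\sum_j\exp(\eta\sum_{r\le t}g_j^r)$, so that $W_0=n$. Since $e^z\le1+z+z^2$ for $|z|\le1$, we have $\ln(W_t/W_{t-1})\le\eta\ip{h^t}{g^t}+\eta^2G^2$, and the last term can be dropped when $g^t=0$. Sum over $t$ and use $\ln W_N\ge\eta\sum_tg^t_j$.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $X_1,\dots,X_N$ be adapted to a filtration $(\mathcal F_t)$, and let $L>0$. Put $X=\sum_tX_t$ and $\tilde X=\sum_t\E[X_t\mid\mathcal F_{t-1}]$.
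\begin{enumerate}
\item[(a)] If all $X_t$ lie in a fixed interval of length $c$, then each of $X-\tilde X$ and $\tilde X-X$ exceeds $c\sqrt{NL}$ with probability at most $e^{-L}$.
\item[(b)] If all $X_t$ lie in $[0,1]$ and $0<\eta\le1$, then each of the inequalities
\[
X\le(1+\eta)\tilde X+L/\eta,\qquad \tilde X\le(1+\eta)(X+L/\eta)
\]
fails with probability at most $e^{-L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the Azuma--Hoeffding inequality~\cite{Hoe63}. For part (b), convexity gives $\E[e^{\theta X_t}\mid\mathcal F_{t-1}]\le\exp((e^\theta-1)\E[X_t\mid\mathcal F_{t-1}])$ for every real $\theta$. Hence $\E\exp(\theta X-(e^\theta-1)\tilde X)\le1$. Apply Markov's inequality with $\theta=\eta$ and with $\theta=-\eta$, and use $e^\eta-1\le\eta(1+\eta)$ and $1-e^{-\eta}\ge\eta/(1+\eta)$.
\end{proof}

\section{The Complexity of Selection in the Evaluation Model}

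In this section we prove Theorems~\ref{thm:proper} and~\ref{thm:lower}. A random pivot splits the players evenly in expectation. Here we can afford a pivot that does so exactly, namely the median.

Fix a weight vector $h$, and let $M=\sum_jh_jH_j$ be the corresponding mixture. For a point $x$, let $q(x)$ be the smallest value $v$ among $H_1(x),\dots,H_n(x)$ such that the indices with $H_j(x)\le v$ have total weight at least $1/2$. Let $h_<$, $h_=$ and $h_>$ be the total weights of the indices with $H_j(x)$ below, equal to, and above $q(x)$. The result of the game between $j$ and the pivot at $x$ is
\[
\phi_j(x)=\begin{cases}
1&\text{if }H_j(x)>q(x),\\
(h_<-h_>)/h_=&\text{if }H_j(x)=q(x),\\
-1&\text{if }H_j(x)<q(x).
\end{cases}
\]

\begin{lemma}[Median Pivot Lemma]\label{lem:median}
For every $x$ we have $|\phi_j(x)|\le1$, $\sum_jh_j\phi_j(x)=0$, and $q(x)\le2M(x)$. Moreover, for every $j$,
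\[
\int|H_j-q|\le2d(P,H_j)+P\phi_j-\int q\phi_j.
\]
\end{lemma}

\begin{proof}
Both $h_<$ and $h_>$ are at most $1/2$, and $h_=>0$. Hence $|h_<-h_>|\le h_=$, which gives the first statement. The second holds by the choice of $\phi_j$ at ties. The third holds because $M(x)\ge(h_=+h_>)q(x)\ge q(x)/2$. Finally, $|H_j-q|=\phi_j\cdot(H_j-q)$ at every point, and $H_j\phi_j\le P\phi_j+2d(P,H_j)$.
\end{proof}

\begin{theorem}[Theorem \ref{thm:proper} Restated]
In the evaluation model there is a proper algorithm that attains factor $3$ with $O(s)$ samples in time $O(ns)$.
\end{theorem}

\begin{proof}
Let $\eta=\eps/20$, $L=\ln(3n/\delta)$ and $T=\lceil L/\eta^2\rceil$. For $t=1,\dots,T$, the algorithm does the following.
\begin{enumerate}
\item Let $h^t_j$ be proportional to $\exp(\eta\sum_{r<t}g^r_j)$. Let $M^t$, $q^t$ and $\phi^t_j$ be the functions defined above for $h^t$.
\item Draw a fresh sample $x$ from $P$ and a fresh sample $y$ from $M^t$.
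\item For every $j$, compute the \emph{gain} and the \emph{overlap}
\[
g^t_j=\phi^t_j(x)-\frac{q^t(y)}{M^t(y)}\,\phi^t_j(y),\qquad
o^t_j=\frac{\min\{H_j(y),q^t(y)\}}{M^t(y)}.
\]
\end{enumerate}
At the end it outputs $H_{\hat\jmath}$, where $\hat\jmath$ maximizes $\sum_to^t_j$. The functions are needed only at $x$ and $y$. A round therefore consists of $2n$ evaluations, two weighted medians and $O(n)$ other operations, which gives the stated time and sample bounds.

We turn to correctness. By Lemma~\ref{lem:median} we have $g^t_j\in[-3,3]$, $o^t_j\in[0,2]$ and $\ip{h^t}{g^t}=0$. Lemma~\ref{lem:hedge} then gives
\begin{equation}\label{eq:regret}
\sum_tg^t_{j^*}\le\frac{\ln n}{\eta}+9\eta T\le10\eta T.
\end{equation}
Since $q^t$ vanishes wherever $M^t$ does, the expectations of $g^t_j$ and $o^t_j$ given the earlier rounds are
\[
P\phi^t_j-\int q^t\phi^t_j\qquad\text{and}\qquad\int\min\{H_j,q^t\}.
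\]
Note that $\sqrt{TL}\le\eta T$. By Lemma~\ref{lem:conc}(a) and a union bound over $2n+1$ events, with probability at least $1-\delta$ we have
\begin{align}
\sum_t\Big(P\phi^t_{j^*}-\int q^t\phi^t_{j^*}\Big)&\le\sum_tg^t_{j^*}+6\eta T,\label{eq:gain}\\
\Big|\sum_to^t_j-\sum_t\int\min\{H_j,q^t\}\Big|&\le2\eta T\qquad\text{for all }j.\label{eq:overlap}
\end{align}
Assume that these hold, and put $\Delta_j=\frac1T\sum_t\int|H_j-q^t|$. Lemma~\ref{lem:median}, \eqref{eq:regret} and \eqref{eq:gain} give $\Delta_{j^*}\le2\OPT+16\eta$. Next,
\[
\int|H_j-q^t|=1+\int q^t-2\int\min\{H_j,q^t\},
\]
and only the last term depends on $j$. So \eqref{eq:overlap} and the choice of $\hat\jmath$ give $\Delta_{\hat\jmath}\le\Delta_{j^*}+8\eta$. Averaging the triangle inequality through $q^t$ over $t$, we get
\[
d(H_{\hat\jmath},H_{j^*})\le\tfrac12(\Delta_{\hat\jmath}+\Delta_{j^*})\le2\OPT+20\eta.
\]
Therefore $d(P,H_{\hat\jmath})\le3\OPT+\eps$.
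\end{proof}

\begin{remark}
The same proof would give factor $2$ if the average of the functions $q^t$ were a probability density. In general it is not. A pointwise median of densities can have integral $0$, or integral close to $2$. We deal with this in Section~\ref{sec:comp} by letting the rank of the pivot move.
\end{remark}

\begin{theorem}[Theorem \ref{thm:lower} Restated]
Let $n\ge2$ and $\eps\le1/8$. Every proper algorithm that attains a finite factor in the evaluation model makes at least $n\ln(1/(4\delta))/(64\eps^2)$ evaluations in the worst case.
\end{theorem}

\begin{proof}
As with the donkeys of~\cite{AGNS24}, we use an input in which every candidate is one small change away from being the right answer. Let $U$ be the uniform distribution on $\{-1,1\}^n$, and let $H_j(z)=1+4\eps z_j$ be densities with respect to $U$. Distinct hypotheses are at distance $2\eps$. Hence if $P=H_i$, the algorithm must output $H_i$ with probability at least $1-\delta$.

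Suppose that the algorithm always makes at most $R$ evaluations, and run it with $P=U$. Let $R_i$ be the expected number of evaluations of $H_i$. Fewer than $n/2$ indices have $R_i>2R/n$, and at most one index is output with probability above $1/2$. Fix an index $i$ of neither kind.

Compare the runs with $P=U$ and with $P=H_i$. An evaluation of $H_j$ at $z$ reveals only $z_j$, and all the distributions involved have independent coordinates. Thus the conditional law of an answer differs between the two runs only at the first evaluation of $H_i$ on a given sample from $P$. The KL divergence of such an answer is $-\frac12\ln(1-16\eps^2)\le16\eps^2$. By the chain rule, the divergence of the first run from the second is at most $32\eps^2R/n$.

The event that the output is not $H_i$ has probability at least $1/2$ in the first run and at most $\delta$ in the second. By the data processing inequality, the divergence is at least $\frac12\ln(1/\delta)-\ln2=\frac12\ln(1/(4\delta))$. The bound on $R$ follows.
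\end{proof}

\section{The Complexity of Selection in the Comparison Model}\label{sec:comp}

Two obstacles remain. Our estimate must have total mass $1$, and we must be able to sample from it without seeing any density values. For the second we use random pivots. For the first we move the pivot down whenever our estimate produces a sample, and up whenever $P$ does. This section proves Theorems~\ref{thm:improper} and~\ref{thm:propercomp}, with the parameters
\[
K=\lceil80/\eps\rceil,\quad\eta=1/K,\quad b=\lceil2K\ln K\rceil,\quad k=Kb,\quad L=\ln(12n/\delta),\quad T=\lceil K^2L\rceil.
\]
Note that $T=O(s)$, and that $K$, $L/\eta$ and $(\ln n)/\eta$ are all at most $\eta T$.

\subsection{Random Pivots}

Fix a weight vector $h$. A \emph{pivot} is a pair $\alpha=(a,\xi)\in[n]\times[0,1]$, and we write $H_\alpha$ for $H_a$. A \emph{random pivot} has $a$ drawn from $h$ and an independent uniform label $\xi$. Denote its law by $\nu$. At a point $x$, pivots are ordered by the value $H_\alpha(x)$, and ties go to the larger label. The \emph{score} of $j$ against $\alpha$ at $x$ is
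\[
\sigma_j(x,\alpha)=\begin{cases}
1&\text{if }H_j(x)>H_\alpha(x),\\
1-\xi&\text{if }H_j(x)=H_\alpha(x),\\
0&\text{if }H_j(x)<H_\alpha(x).
\end{cases}
\]
Thus $u(x,\alpha)=\sum_jh_j\sigma_j(x,\alpha)$ is the probability that a random pivot beats $\alpha$ at $x$.

When $k$ pivots are listed from best to worst, \emph{block $\ell$} consists of the positions $(\ell-1)b+1,\dots,\ell b$. For each \emph{level} $\ell\in\{1,\dots,K\}$ we define two procedures.
\begin{itemize}
\item $\Select(h,\ell,x)$: Draw $k$ independent random pivots and a uniform position in block $\ell$. Return the pivot that has this position at $x$.
\item $\Trial(h,\ell)$: Draw independent random pivots $\alpha_1,\dots,\alpha_k$ and a sample $y$ from $H_{\alpha_1}$. If $\alpha_1$ lies in block $\ell$ at $y$, \emph{succeed} and return $(y,\alpha_1)$. Otherwise \emph{fail}.
\end{itemize}
Both take time $O(k)$ and only compare densities. We also add a bottom level $\ell=K+1$. There $\Trial$ always fails, and $\Select$ returns a dummy pivot $\bot$, with $H_\bot\equiv0$ and $\sigma_j(x,\bot)=u(x,\bot)=1$.

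\begin{definition}
A pair $(x,\alpha)$ is \emph{bad} at level $\ell$ if $|u(x,\alpha)-\eta\ell|>2\eta$.
\end{definition}

Fix a level $\ell$, and write $\alpha_x$ for the output of $\Select(h,\ell,x)$. Taking expectations over $\alpha_x$, define
\begin{gather*}
Q(x)=\E[H_{\alpha_x}(x)],\qquad m=\int Q,\qquad f_j(x)=\E[\sigma_j(x,\alpha_x)],\\
c_j=\int\E[\sigma_j(x,\alpha_x)H_{\alpha_x}(x)]\,dx,\qquad D_j=H_jf_j-c_j.
\end{gather*}
The function $Q$ is our current estimate, and $m$ is its mass.

\begin{lemma}[Random Pivot Lemma]\label{lem:pivot}
The following hold for every $h$ and $\ell$.
\begin{enumerate}
\item[(a)] The probability that $\Trial$ succeeds with $y$ in a set $S$ is $\frac1K\int_SQ$. The expectation of $\sigma_j$ on the output of $\Trial$, counting a failure as $0$, is $c_j/K$.
\item[(b)] For every $j$, we have $\int(H_j-Q)_+\le D_j\le d(P,H_j)+Pf_j-c_j$.
\item[(c)] $\Trial$ returns a bad pair with probability at most $K^{-3}$. For every $x$, the pair $(x,\alpha_x)$ is bad with probability at most $K^{-2}$.
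\end{enumerate}
\end{lemma}

\begin{proof}
At level $K+1$ we have $Q\equiv0$, $f_j\equiv1$, $c_j=0$ and $D_j=1$, and the pair $(x,\bot)$ is not bad. All three parts are then immediate, so let $\ell\le K$.

Let $\beta(u)$ be the probability that a binomial variable with parameters $k-1$ and $u$ lies between $(\ell-1)b$ and $\ell b-1$. Given $\alpha_1=\alpha$, the probability that $\alpha_1$ lies in block $\ell$ at $x$ is $\beta(u(x,\alpha))$. A pivot in the block is returned by $\Select$ with probability $1/b$, and the $k$ pivots are exchangeable. Hence the law of $\alpha_x$ is
\begin{equation}\label{eq:law}
K\beta(u(x,\alpha))\,\nu(d\alpha).
\end{equation}

For (a), let $\psi(x,\alpha)$ be any nonnegative measurable function. Its expectation on the output of $\Trial$, counting a failure as $0$, is
\[
\iint\psi(x,\alpha)H_\alpha(x)\beta(u(x,\alpha))\,\nu(d\alpha)\,dx
=\frac1K\int\E[\psi(x,\alpha_x)H_{\alpha_x}(x)]\,dx.
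\]
Take $\psi$ to be the indicator of $x\in S$, and then $\psi=\sigma_j$.

For (b), note that $(H_j(x)-H_\alpha(x))_+=\sigma_j(x,\alpha)(H_j(x)-H_\alpha(x))$ for every $\alpha$. Hence
\[
D_j=\int\E\big[(H_j(x)-H_{\alpha_x}(x))_+\big]\,dx,
\]
and the first inequality is Jensen's. The second holds because $f_j$ has values in $[0,1]$.

For (c), if $z$ lies between $(\ell-1)b$ and $\ell b-1$, then $z/(k-1)$ lies between $\eta(\ell-1)$ and $\eta\ell$. If $|u-\eta\ell|>2\eta$, this interval lies on one side of $u$, at distance more than $\eta$ from it. Hoeffding's inequality~\cite{Hoe63} gives $\beta(u)\le\exp(-2\eta^2(k-1))\le K^{-3}$, where we used $k\ge2K^2\ln K$. This proves the statement about $\Trial$. The statement about $\alpha_x$ follows from \eqref{eq:law}.
\end{proof}

\subsection{Improper Selection}

\begin{theorem}[Theorem \ref{thm:improper} Restated]
With $O(s)$ samples and in time $O(s(n+\eps^{-3}\log(1/\eps)))$, one can construct in the comparison model a sampler for a distribution $\hat Q$ such that, with probability at least $1-\delta$, $d(\hat Q,H_j)\le d(P,H_j)+\eps$ for all $j$. The sampler runs in time $O(\eps^{-3}\log^2(1/\eps))$.
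\end{theorem}

\begin{proof}
Let $p=1/(K+1)$ and $N=(K+1)T$, so that $pN=T$. The algorithm starts at level $\ell^1=1$ and makes $N$ steps. In step $t$ it uses the weights $h^t_j$ proportional to $\exp(\eta\sum_{r<t}g_j^r)$, and does one of the following.
\begin{itemize}
\item With probability $p$ it makes a \emph{data step}. It draws a fresh sample $x$ from $P$ and lets $\alpha=\Select(h^t,\ell^t,x)$. It sets $g^t_j=\sigma_j(x,\alpha)$ for all $j$, and $\ell^{t+1}=\max\{\ell^t-1,1\}$.
\item With probability $Kp$ it runs $\Trial(h^t,\ell^t)$. On a \emph{success} with output $(y,\alpha)$, it sets $g^t_j=-\sigma_j(y,\alpha)$ for all $j$, and $\ell^{t+1}=\ell^t+1$. On a failure it sets $g^t=0$ and $\ell^{t+1}=\ell^t$.
\end{itemize}
The output is the following sampler. An \emph{attempt} picks a uniform $t\in[N]$ and runs $\Trial(h^t,\ell^t)$ with fresh randomness. The sampler makes up to $b$ independent attempts and returns the point found by the first one that succeeds. If all fail, it returns a sample from $H_1$. Let $\hat Q$ be the law of the returned point. The sampler takes time $O(bk)=O(\eps^{-3}\log^2(1/\eps))$.

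Let $\Nd$ and $\Ns$ be the numbers of data steps and of successes among the $N$ steps. Let $\Nb$ count the steps of these two kinds whose pair is bad for the current weights and level. The first claim says that the moving level makes the weighted gains nearly cancel.

\begin{claim}\label{cl:balance}
In every run, $\Ns\le\Nd+K$ and
\[
\sum_t\ip{h^t}{g^t}\le3\eta\Nd+2\eta\Ns+\Nb.
\]
\end{claim}

\begin{proof}
The level starts at $1$ and never exceeds $K+1$. A success increases it by one, and a data step decreases it by at most one. This gives the first statement.

For the second, consider the potential $\eta\ell(\ell-1)/2$, which starts at zero and is never negative. A success at level $\ell$ increases it by $\eta\ell$. A data step at level $\ell$ decreases it by $\eta(\ell-1)$, also when $\ell=1$. Therefore
\[
\sum_{\text{data steps}}\eta\ell^t-\sum_{\text{successes}}\eta\ell^t\le\eta\Nd.
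\]
Now $\ip{h^t}{g^t}$ equals $u(x,\alpha)$ in a data step and $-u(y,\alpha)$ in a success. Replacing $\eta\ell^t$ by this value of $u$ changes a term by at most $2\eta$ if the pair is not bad, and by at most $1$ if it is bad.
\end{proof}

Write $Q^t,m^t,f_j^t,c_j^t,D_j^t$ for the quantities of Lemma~\ref{lem:pivot} at $(h^t,\ell^t)$. A bar denotes the average over $t\in[N]$, as in $\bar Q=\frac1N\sum_tQ^t$. Let $A_j$ be the sum of the scores of $j$ in the data steps, and $B_j$ the sum of its scores in the successes, so that $\sum_tg^t_j=A_j-B_j$.

Each of $A_j,B_j,\Nd,\Ns,\Nb$ is a sum of $N$ adapted variables in $[0,1]$. By parts (a) and (c) of Lemma~\ref{lem:pivot}, the corresponding sums of conditional expectations satisfy
\begin{equation}\label{eq:means}
\tilde A_j=T\cdot P\bar f_j,\qquad\tilde B_j=T\bar c_j,\qquad
\tilde N_{\mathrm{data}}=T,\qquad\tilde N_{\mathrm{succ}}=T\bar m,\qquad
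\tilde N_{\mathrm{bad}}\le2\eta^2T.
\end{equation}
Call the run \emph{typical} if both inequalities of Lemma~\ref{lem:conc}(b) hold for all of these $2n+3$ sums. This fails with probability at most $(4n+6)e^{-L}\le\delta$.

\begin{claim}\label{cl:typical}
In a typical run, $\Nd\le2T$ and $\bar m\le1+6\eta$. Moreover, for every $j$,
\[
|B_j/T-\bar c_j|\le4\eta\qquad\text{and}\qquad\bar D_j\le d(P,H_j)+26\eta.
\]
\end{claim}

\begin{proof}
Recall that $L/\eta\le\eta T$ and $K\le\eta T$. From \eqref{eq:means} we get $\Nd\le(1+2\eta)T$ and $\Nb\le3\eta T$. Claim~\ref{cl:balance} gives $\Ns\le(1+3\eta)T$, and hence
\[
T\bar m\le(1+\eta)(\Ns+\eta T)\le(1+\eta)(1+4\eta)T\le(1+6\eta)T.
\]
In particular $\Nd$ and $\Ns$ are at most $2T$, and so are all the $A_j$ and $B_j$. For a sum $X\le2T$, the inequalities of Lemma~\ref{lem:conc}(b) imply $|X-\tilde X|\le4\eta T$. This gives the bound on $B_j$.

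At most $4T$ of the vectors $g^t$ are nonzero. By Lemma~\ref{lem:hedge} and Claim~\ref{cl:balance},
\[
A_j-B_j\le(6+4+3)\eta T+\eta T+4\eta T=18\eta T.
\]
Thus $T(P\bar f_j-\bar c_j)=\tilde A_j-\tilde B_j\le26\eta T$. Averaging Lemma~\ref{lem:pivot}(b) over $t$ gives the bound on $\bar D_j$.
\end{proof}

\begin{claim}\label{cl:sampler}
In a typical run, $d(\hat Q,H_j)\le\bar D_j+7\eta$ for every $j$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:pivot}(a), an attempt returns a point in $S$ with probability $\frac1K\int_S\bar Q$. Hence $\hat Q$ has a density that is at least $\rho(\bar m)\bar Q$, where
\[
\rho(z)=\frac1K\sum_{i=0}^{b-1}\Big(1-\frac zK\Big)^i.
\]
The function $\rho$ is decreasing on $[0,K]$, and $e^{-b/K}\le\eta$. So
\[
\rho(\bar m)\ge\rho(1+6\eta)\ge\frac{1-e^{-b/K}}{1+6\eta}\ge1-7\eta.
\]
By convexity of $z\mapsto z_+$ and Lemma~\ref{lem:pivot}(b),
\[
d(\hat Q,H_j)\le\int\big(H_j-(1-7\eta)\bar Q\big)_+\le7\eta+\int(H_j-\bar Q)_+\le7\eta+\bar D_j.\qedhere
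\]
\end{proof}

The last two claims show that in a typical run $d(\hat Q,H_j)\le d(P,H_j)+33\eta\le d(P,H_j)+\eps$ for all $j$. Taking $j=j^*$ and using the triangle inequality gives $d(P,\hat Q)\le2\OPT+\eps$.

It remains to bound the cost. If the algorithm is about to make more than $2T$ data steps, we stop it and output $H_1$. This does not affect typical runs. Every run then uses at most $2T=O(s)$ samples, and by Claim~\ref{cl:balance} it has at most $3T$ successes. Each of the $N$ steps takes time $O(k)$. The weights change only in the $O(T)$ data steps and successes. In each of these we spend $O(n)$ more time to compute the scores and to build and store a new sampling table. For each $t$ we store $\ell^t$ and a pointer to the current table. The total time is $O(Tn+Nk)=O(s(n+\eps^{-3}\log(1/\eps)))$.
\end{proof}

\begin{remark}
The mass $m^t$ of a single estimate can be as large as $K$, and the algorithm never estimates it. A large mass makes successes frequent, and each success moves the pivot down. This is why only the average $\bar m$ enters the analysis.
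\end{remark}

\subsection{Proper Selection}

The number $\bar D_j$ bounds the distance from $H_j$ to $\hat Q$ up to $7\eta$, and it can be estimated without further samples from $P$. We output the hypothesis with the smallest estimate.

\begin{theorem}[Theorem \ref{thm:propercomp} Restated]
In the comparison model there is a proper algorithm that attains factor $3$ with $O(s)$ samples in time $O(s(n+1/\eps)\eps^{-2}\log(1/\eps))$.
\end{theorem}

\begin{proof}
Run the algorithm of Theorem~\ref{thm:improper}. Then, for every $j$, repeat the following $T$ times independently: pick a uniform $t\in[N]$, draw $x$ from $H_j$, and record the score of $j$ against $\Select(h^t,\ell^t,x)$ at $x$. Let $F_j$ be the average of the recorded scores. Output $H_{\hat\jmath}$, where $\hat\jmath$ minimizes $F_j-B_j/T$. The additional time is $O(nTk)$, which gives the stated bound.

Given the first stage, $F_j$ has expectation $H_j\bar f_j$. By Hoeffding's inequality it is within $\eta$ of this value except with probability $2e^{-L}$. So with probability at least $1-(6n+6)e^{-L}\ge1-\delta$, this holds for all $j$ and the run is typical.

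Since $\bar D_j=H_j\bar f_j-\bar c_j$, Claim~\ref{cl:typical} then shows that $F_j-B_j/T$ is within $5\eta$ of $\bar D_j$ for all $j$. Hence $\bar D_{\hat\jmath}\le\bar D_{j^*}+10\eta\le\OPT+36\eta$. By Claim~\ref{cl:sampler},
\begin{align*}
d(P,H_{\hat\jmath})&\le d(P,H_{j^*})+d(H_{j^*},\hat Q)+d(\hat Q,H_{\hat\jmath})\\
&\le\OPT+(\OPT+33\eta)+(\OPT+43\eta)\le3\OPT+\eps.\qedhere
\end{align*}
\end{proof}

\end{document}
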